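\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}

\title{Hidden Hopsets for Differential Privacy:\\
$(1+\gamma)$-Approximate Distances with Quasi-Polylogarithmic Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the private distance problem, introduced by Sealfon (PODS'16), an undirected graph is public, its edge weights are private, and all pairwise distances are to be released under differential privacy.
A purely additive error must be polynomial in the number $n$ of vertices.
Ghazi, Kumar, Manurangsi and Nelson asked whether the additive error can be $n^{o(1)}$ once a multiplicative error is also allowed.
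The published bounds do not go below $n^{1/3}$, even for large constant factors.

We answer this question with a bound far smaller than the one it asks for.
For every $\gamma\in(0,1]$, there is an $\varepsilon$-differentially private algorithm with multiplicative error $1+\gamma$ and additive error $\varepsilon^{-1}(\gamma^{-1}\log n)^{O(\log\log n)}$.
On planar graphs, the additive error is $O(\varepsilon^{-1}\gamma^{-3}\log^9 n)$.
Both results follow from a meta-theorem, which says that the mere existence of a hopset with low congestion suffices for private release, even if the hopset depends on the private weights.
Its proof uses a level-by-level softmax resembling the one that Gima, Kumabe and Yoshida used for Lipschitz continuous dynamic programming.
We then construct such hopsets in all undirected graphs.
Our algorithms do not run in polynomial time.
\end{abstract}

\section{Introduction}

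Private release of distances, introduced by Sealfon~\cite{Sealfon}, models a network whose layout is known but whose edge lengths are sensitive, such as a road map with travel times measured from its users.
The goal is to publish estimates of all distances while hiding any change of the lengths of $\ell_1$ norm at most one (see \Cref{sec:dp} for the definition).

Most work on this problem measures only the additive error, which must be $\widetilde\Omega(n^{1/4})$ on $n$-vertex graphs~\cite{Discrepancy}.
The lower bounds do not apply when a multiplicative error is allowed as well.
Ghazi, Kumar, Manurangsi and Nelson~\cite{GKMN} initiated the study of this relaxation, and left open whether it permits additive error $n^{o(1)}$.

Let $G=(V,E)$ be a connected undirected graph with $n\ge 2$ vertices, let $w\in\mathbb{R}_{\ge0}^E$ be its weight vector, and let $d_w$ be the shortest-path distance.
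We call an algorithm \emph{$(1+\gamma,\beta)$-accurate} on $w$ if, with probability at least $1-n^{-2}$, its output $D$ satisfies
\[
 d_w(u,v)\le D(u,v)\le(1+\gamma)\,d_w(u,v)+\beta\qquad\text{for all }u,v\in V.
\]
We abbreviate ``$\varepsilon$-differentially private'' to $\varepsilon$-DP.

\begin{theorem}\label{thm:main}
For any $\varepsilon>0$ and $\gamma\in(0,1]$, there is an $\varepsilon$-DP algorithm that is $(1+\gamma,\beta)$-accurate on every weighted graph, where
$\beta=\varepsilon^{-1}(\gamma^{-1}\log n)^{O(\log\log n)}$.
\end{theorem}

For constant $\gamma$, and even for $\gamma=1/\mathrm{polylog}\,n$, the additive error is $\varepsilon^{-1}2^{O((\log\log n)^2)}$.
The earlier bounds for general graphs are as follows.
\begin{itemize}
\itemsep=0pt
\item Under $\varepsilon$-DP, multiplicative error $2r-1$ is known with additive error $\widetilde O_r(n^{(r+1)/(2r+1)}/\varepsilon)$~\cite{GKMN}. The exponent exceeds $1/2$ for every $r$.
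\item Under the weaker $(\varepsilon,\delta)$-DP, multiplicative error $2r-1$ is known with additive error $\widetilde O_r(n^{(r+1)/(3r+1)}/\varepsilon)$~\cite{GKMN}. The exponent exceeds $1/3$ for every $r$.
\item Fan, Liu and Zou~\cite{FLZ} recently obtained purely additive error $n^{1/3+o(1)}/\varepsilon$ under $(\varepsilon,\delta)$-DP, when neighboring inputs differ on a single edge.
\end{itemize}

\Cref{thm:main} is derived from two statements about hopsets.
The \emph{congestion} of a family of paths is the largest number of its members that contain one edge.
A family $\cH$ of paths in $G$ is an \emph{$(h,Q,\eta)$-hopset at scale $t$} for $w$ if it has congestion at most $Q$ and the following holds.
Any $u,v$ with $d_w(u,v)\le t$ are joined by a concatenation of at most $h$ members of $\cH$, each traversed in either direction, of total weight at most $d_w(u,v)+\eta t$.

The first statement is a meta-theorem. Its algorithm is not given a hopset, and the hopset may depend arbitrarily on $w$.

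\begin{theorem}\label{thm:meta}
For any $\varepsilon>0$, $\gamma\in(0,1]$ and integers $h,Q\ge1$, there are a number $\eta=\Theta(\gamma/\log n)$, depending only on $\gamma$ and $n$, and an $\varepsilon$-DP algorithm with the following property.
If $w$ has an $(h,Q,\eta)$-hopset at every scale $t>0$, then the algorithm is $(1+\gamma,\beta)$-accurate on $w$, where
$\beta=O(\varepsilon^{-1}\gamma^{-2}hQ\log^5n)$.
\end{theorem}

The second statement does not involve privacy.

\begin{theorem}\label{thm:hopset}
Let $\eta\in(0,1]$, $k=\lceil\log_{3/2}(2\log_2n)\rceil$ and $b=\lceil64k/\eta\rceil$.
Every weighted undirected graph has, at every scale, an $(h,Q,\eta)$-hopset with $h=O(b^k\log n)$ and $Q=O(b^3+k\log n)$.
\end{theorem}

Where better hopsets exist, \Cref{thm:meta} gives polylogarithmic error.

\begin{theorem}\label{thm:planar}
For any $\varepsilon>0$ and $\gamma\in(0,1]$, there is an $\varepsilon$-DP algorithm that is $(1+\gamma,O(\varepsilon^{-1}\gamma^{-3}\log^9n))$-accurate on every weighted planar graph.
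\end{theorem}

\begin{theorem}\label{thm:doubling}
For any $\varepsilon>0$, $\gamma\in(0,1]$ and $\kappa\ge1$, there is an $\varepsilon$-DP algorithm that is $(1+\gamma,\varepsilon^{-1}(\gamma^{-1}\log n)^{O(\kappa)})$-accurate on every $w$ for which $d_w$ has doubling dimension at most $\kappa$.
\end{theorem}

For comparison, the best published purely additive error on planar graphs is $n^{1/4+o(1)}/\varepsilon$~\cite{FLZ}, and the discrepancy bound behind the $\widetilde\Omega(n^{1/4})$ lower bound already holds for planar graphs~\cite{Discrepancy}.

Our results concern the error that is achievable, and they have two limitations.
Unlike the algorithms cited above, ours use exhaustive search and do not run in polynomial time.
We also do not know whether the error in \Cref{thm:main} can be made polylogarithmic.

\subsection{Technical Overview}

If an $(h,Q,\eta)$-hopset were public, we could release the weight of each of its paths with Laplace noise of scale $Q/\varepsilon$.
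Each distance would then collect only $h$ noise terms.
However, a good hopset is built from shortest paths, and these cannot be released privately~\cite{Sealfon}.
We therefore publish only \emph{shortcuts}, which consist of two endpoints and a length, and we keep the underlying paths hidden.

One could try to choose all shortcuts at once by the exponential mechanism, scoring a choice by how many pairs it serves.
This fails because shortcuts have very different \emph{loads}.
A few of them serve about $n^2$ pairs, which forces a high temperature.
Many others serve only one pair, and the mechanism would lose them at that temperature.

Gima, Kumabe and Yoshida~\cite{GKY} met a similar difficulty in making dynamic programming Lipschitz continuous.
Their solution is to work on a decomposition of logarithmic depth and to replace each maximum by a softmax whose temperature is proportional to the value of the current subproblem.
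The losses in quality and in stability then only add up over the levels.
Our scheme resembles theirs and likewise ties the temperature to the scale, but there is an essential difference.
Their decomposition is fixed by the public graph, whereas ours is itself secret and has to be discovered from the top down.

Our levels are the loads.
Suppose that $N$ pairs are routed with at most $h$ hops each, and that every hidden path has load at most $c$.
Then the total quality of the routing has sensitivity $O(cQ)$, while only $O(hN/c)$ hidden paths have load above $c/2$.
A softmax at temperature about $cQ/\varepsilon$ turns that many paths into public shortcuts.
It loses the temperature times the length of its output, which is $\widetilde O(hQN/\varepsilon)$ regardless of $c$.
The score of an output is the quality of its \emph{best hidden completion}.
Thus the chosen shortcuts need not belong to the hopset we started from, but they can always be completed with load $c/2$.
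After $O(\log n)$ levels, nothing is hidden.

This gives a guarantee on average over pairs.
To reach every pair, we repeat the process $O(\log n)$ times on the pairs that are not yet served, lowering the target length slightly each time.
This is why \Cref{thm:meta} needs accuracy $\eta=\Theta(\gamma/\log n)$.

For \Cref{thm:hopset}, we keep a family of short paths such that every ball of comparable radius meets at most $c$ of them.
We cut the paths into smaller pieces and place a hub wherever about $c^{2/3}$ pieces come close together.
Each neighborhood receives at most $c^{1/3}$ hubs, so joining all nearby pairs of hubs takes only $c^{2/3}$ paths there.
Rerouting through the hubs replaces $c$ by roughly $c^{2/3}$ at a smaller scale, and $O(\log\log n)$ such rounds suffice.

\subsection{Related Work}

Sealfon~\cite{Sealfon} obtained additive error $O(n\log n/\varepsilon)$ on general graphs and polylogarithmic error on trees.
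Additive error $\widetilde O(\sqrt n/\varepsilon)$ under $(\varepsilon,\delta)$-DP was shown in~\cite{CNX,FLL,GKMN}, and $\widetilde O(n^{2/3}/\varepsilon)$ under $\varepsilon$-DP in~\cite{CNX,GKMN}.
Dinitz et al.~\cite{Dinitz} extended the tree mechanism to graphs with small separators, using a decomposition determined by the public graph.
The closest work to ours is the multiplicative algorithm of~\cite{GKMN}, which privatizes a Thorup--Zwick construction on a random sample of vertices.

For polynomially many linear queries, multiplicative slack is known to permit polylogarithmic additive error under $(\varepsilon,\delta)$-DP~\cite{PREM}.
A distance is a minimum of exponentially many linear queries, so that result does not directly cover it.
Bounding sensitivity by optimizing over a capacitated hidden solution is familiar from node privacy~\cite{KNRS}.
Randomized choices along a shallow recursion were used for Lipschitz continuous shortest paths by Kumabe and Yoshida~\cite{KY}.

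Hopsets of near-linear size with $(\eta^{-1}\log\log n)^{O(\log\log n)}$ hops are known~\cite{EN,HP}, building on the emulators of~\cite{EP,TZ}.
These results bound the number of shortcuts, and we need to bound their congestion.
From this line of work we borrow the jump from the first hub near a path to the last one, and the doubly exponential schedule of parameters.
Shortcuts with bounded congestion also appear in flow emulators~\cite{HHLRS}.
Our planar hopset is the portal construction of Thorup~\cite{Thorup}.

\subsection{Organization}

\Cref{sec:prelim} collects the facts we need about trees and differential privacy.
\Cref{sec:meta} proves \Cref{thm:meta}.
\Cref{sec:hopset} proves \Cref{thm:hopset} and deduces \Cref{thm:main}.
\Cref{sec:special} proves \Cref{thm:planar,thm:doubling}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Paths and Trees}

Graphs are simple.
Paths are simple as well, and may consist of a single vertex.
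Families of paths are finite multisets.
We write $w(P)$ for the weight of a path $P$, $d$ for $d_w$, and $B(x,r)=\{y\in V: d(x,y)\le r\}$.
A \emph{pair} is an unordered pair of distinct vertices.

The following centroid decomposition is standard, and underlies the tree mechanism of~\cite{Sealfon}.

\begin{lemma}\label{lem:tree}
A rooted tree with at most $n$ vertices has a family of paths of congestion at most $\log_2n+1$ such that every path starting at the root is a concatenation of at most $2(\log_2n+1)$ members.
\end{lemma}
\begin{proof}
Choose a vertex $z$ whose removal leaves components of at most half the size.
Add the path from the root to $z$ and each edge from $z$ to a child.
Recurse on every component, rooted at its topmost vertex.
There are at most $\log_2n+1$ levels of recursion, and the paths added at one level are edge-disjoint.
A path from the root either avoids $z$, or ends at $z$, or enters a component below $z$ after two of the added paths.
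So it uses at most two members per level.
\end{proof}

\subsection{Differential Privacy}\label{sec:dp}

Weight vectors $w,w'$ are \emph{neighbors} if $\|w-w'\|_1\le1$.
An algorithm $\mathcal A$ is $\varepsilon$-DP if $\Pr[\mathcal A(w)\in F]\le e^\varepsilon\Pr[\mathcal A(w')\in F]$ for all neighbors $w,w'$ and all events $F$.
Adding independent Laplace noise of scale $1/\varepsilon$ to each weight is $\varepsilon$-DP.
If several algorithms are run in sequence, each possibly depending on the earlier outputs, then their privacy parameters add up~\cite{DR}.

Let $Y$ be a finite nonempty set that does not depend on $w$, and let $s_w\colon Y\to\mathbb R$ be a score.
The \emph{softmax} at temperature $T$, or exponential mechanism, outputs $y\in Y$ with probability proportional to $\exp(s_w(y)/T)$.

\begin{lemma}\label{lem:softmax}
For every $\lambda>0$, the softmax has the following properties.
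\begin{enumerate}
\itemsep=0pt
\item If $|s_w(y)-s_{w'}(y)|\le\Delta$ for all $y$ and all neighbors $w,w'$, then it is $(2\Delta/T)$-DP.
\item With probability at least $1-e^{-\lambda}$, its output has score at least $\max_Y s_w-T(\ln|Y|+\lambda)$.
\item If $F\subseteq Y$ has an injection $\iota\colon F\to Y$ with $s_w(\iota(y))\ge s_w(y)+T\lambda$ for all $y\in F$, then the output lies in $F$ with probability at most $e^{-\lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two items are due to McSherry and Talwar~\cite{MT}.
For the third, the probability of $y\in F$ is at most $e^{-\lambda}$ times that of $\iota(y)$, and we sum over $F$.
\end{proof}

\section{Private Algorithms from Hidden Hopsets}\label{sec:meta}

This section proves \Cref{thm:meta}.
After the definitions in \Cref{sec:defs}, we dispose of very long distances in \Cref{sec:base}.
\Cref{sec:halve} analyzes one softmax step, \Cref{sec:scale} combines steps to handle one scale, and \Cref{sec:together} combines the scales.

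\subsection{Definitions}\label{sec:defs}

We may assume $h\le n$ and $\gamma^{-1}\le n$, since otherwise \Cref{lem:base} below already gives the theorem.
Set
\[
 I=\lfloor\log_{4/3}n^2\rfloor+1,\quad
 J=\lceil\log_2(hn^2)\rceil+1,\quad
 \eta=\frac{\gamma}{8I},\quad
 M=\Big\lceil\frac{40Jh}{\eta}\Big\rceil,\quad
 \lambda=C\ln n,
\]
where $C$ is a large absolute constant.
As $M$ is polynomial in $n$, we can assume $n^2(M+1)\le e^\lambda$.

A \emph{shortcut} is a triple $(u,v,\ell)$ with $u,v\in V$ and $\ell\ge0$, viewed as an undirected edge of length $\ell$.
It is \emph{valid} if $\ell\ge d(u,v)$.
The algorithm maintains a public set $S$ of shortcuts, which starts empty and only grows.

The algorithm treats a list of scales $t$ one after another.
At scale $t$, a pair is \emph{covered} if it is joined by a walk in $S$ of length at most $t$.
Put $\theta=t/M$ and $t_i=(1-2\eta i)t$.
The scale consists of \emph{phases} $i=0,\dots,I-1$.
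In phase $i$, we use
\[
 N=n^2(3/4)^i\ge1,\qquad g(x)=\min\{\eta t,\ \max\{0,\ t_i-x\}\},
\]
and we let $U$ be the set of pairs that are not covered when the phase begins.
The \emph{gain} function $g$ is non-increasing and $1$-Lipschitz.

A \emph{plan with load $c$} consists of the following data.
\begin{itemize}
\itemsep=0pt
\item A family of paths in $G$ of congestion at most $Q$, called the \emph{hidden paths}.
\item At most $N$ pairs from $U$, and a \emph{route} for each. A route is a sequence of at most $h$ \emph{hops} leading from one vertex of the pair to the other. Each hop is a hidden path or a shortcut in $S$, traversed in either direction.
\end{itemize}
We require that each hidden path occur at most $c$ times in all routes together.
The \emph{length} of a route is the sum of the weights of its hidden paths and the lengths of its shortcuts.
The \emph{value} of a plan is the sum of $g(\text{length})$ over its routes.
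Let $\opt(S,c)$ be the largest value of a plan with load $c$.
Given the earlier outputs, the set of plans does not depend on $w$, although their values do.

\subsection{Base Case}\label{sec:base}

We begin with the input perturbation of~\cite{Sealfon}.
Let $R=20n\ln n/\varepsilon$.

\begin{lemma}\label{lem:base}
There is an $(\varepsilon/2)$-DP algorithm whose output $D_0$ satisfies $d\le D_0\le d+R$ on all pairs with probability at least $1-n^{-3}$.
\end{lemma}
\begin{proof}
Let $L=10\ln n/\varepsilon$.
Draw independent Laplace variables $Z_e$ of scale $2/\varepsilon$, put $\hat w_e=\max\{0,w_e+Z_e+L\}$, and output $D_0=d_{\hat w}$.
Each $|Z_e|$ exceeds $L$ with probability $n^{-5}$.
If none does, then $w_e\le\hat w_e\le w_e+2L$ for all $e$, and a path has fewer than $n$ edges.
\end{proof}

\subsection{Halving the Load}\label{sec:halve}

Fix a scale, a phase and a number $c$ with $1\le c\le2hN$.
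Let $K=\lceil2hN/c\rceil$, so that $cK\le4hN$.
We describe the procedure $\textsc{Halve}(c)$.

A \emph{marked plan} is a plan with load $c$ together with a list $W_1,\dots,W_K$ of different members of its hidden family, such that every other hidden path occurs at most $c/2$ times.
A \emph{proposal} is a list $y=(u_j,v_j,\ell_j)_{j=1}^K$ with $u_j,v_j\in V$ and $\ell_j\in\{0,\theta,2\theta,\dots,t\}$.
A marked plan \emph{fits} $y$ if $W_j$ has endpoints $u_j,v_j$ for every $j$.
Let $Y$ be the set of proposals that some marked plan fits.
This set does not depend on $w$, membership in it does not depend on the numbers $\ell_j$, and $|Y|\le(n^2(M+1))^K\le e^{\lambda K}$.

For a marked plan $\Pi$ that fits $y$, let $\val_w(\Pi,y)$ be its value when each occurrence of $W_j$ is given length $\ell_j$ instead of $w(W_j)$.
Define
\begin{equation}\label{eq:score}
 s_w(y)=\max_{\Pi\text{ fits }y}\Big(\val_w(\Pi,y)-2c\sum_{j=1}^K\max\{0,\ w(W_j)-\ell_j\}\Big).
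\end{equation}
We call the subtracted term the \emph{penalty}.
The procedure draws $y$ by the softmax at temperature
\[
 T=c\theta/\lambda .
\]
It then adds the shortcut $(u_j,v_j,\ell_j+\theta)$ to $S$ for every $j$ with $\ell_j<t$.

We analyze privacy first.

\begin{lemma}\label{lem:private}
$\textsc{Halve}(c)$ is $(4Q\lambda/\theta)$-DP.
\end{lemma}
\begin{proof}
Fix $y$, a marked plan that fits it, and neighbors $w,w'$.
An unmarked hidden path $W$ occurs at most $c/2$ times, and $g$ is $1$-Lipschitz.
So $W$ contributes at most $(c/2)|w(W)-w'(W)|$ to the change of the expression maximized in~\eqref{eq:score}.
A marked path $W$ enters only through the penalty and contributes at most $2c|w(W)-w'(W)|$.
Since the hidden family has congestion at most $Q$, the total change is at most $2cQ\|w-w'\|_1\le2cQ$.
The same bound holds for the maximum.
\Cref{lem:softmax}(1) gives the privacy parameter $4cQ/T=4Q\lambda/\theta$.
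\end{proof}

Next we show that no length is understated.

\begin{lemma}\label{lem:valid}
With probability at least $1-Ke^{-\lambda}$, all shortcuts added by $\textsc{Halve}(c)$ are valid.
\end{lemma}
\begin{proof}
Fix $j$, and let $F$ be the set of $y\in Y$ with $\ell_j<t$ and $\ell_j+\theta<d(u_j,v_j)$.
Let $\iota$ increase $\ell_j$ by $\theta$.
This is an injection from $F$ to $Y$, and the same marked plans fit $y$ and $\iota(y)$.
In each of them, $w(W_j)\ge d(u_j,v_j)>\ell_j+\theta$, so $\iota$ lowers the penalty by exactly $2c\theta$.
It lowers the value by at most $c\theta$, because $W_j$ occurs at most $c$ times.
Hence $s_w(\iota(y))\ge s_w(y)+c\theta=s_w(y)+T\lambda$.
Apply \Cref{lem:softmax}(3) and take a union bound over $j$.
\end{proof}

Finally, we bound the loss in value.

\begin{lemma}\label{lem:value}
Let $S$ and $S'$ be the sets of shortcuts before and after $\textsc{Halve}(c)$.
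With probability at least $1-e^{-\lambda}$, we have
$\opt(S',c/2)\ge\opt(S,c)-10\theta hN$.
\end{lemma}
\begin{proof}
Take a plan with load $c$ and value $\opt(S,c)$.
Discard its routes of zero gain, and then its unused hidden paths.
Every remaining hidden path has weight less than $t$.
There are at most $hN$ hops, so at most $K$ hidden paths occur more than $c/2$ times.
Mark them, and pad the list to length $K$ with new, unused single-vertex paths.
Let $\ell_j$ be $w(W_j)$ rounded up to a multiple of $\theta$, which is at most $t$.
For this proposal the penalty is zero, and each hop has grown by at most $\theta$.
Therefore
\[
 \max_Y s_w\ge\opt(S,c)-\theta hN.
\]
By \Cref{lem:softmax}(2), with probability at least $1-e^{-\lambda}$, the score of the sampled proposal $y$ is below this maximum by at most
\[
 T\lambda(K+1)=c\theta(K+1)\le2c\theta K\le8\theta hN.
\]

Let $\Pi$ attain the maximum in~\eqref{eq:score} for $y$.
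The penalty is nonnegative, so $\val_w(\Pi,y)\ge s_w(y)$.
Discard the routes that contribute zero to $\val_w(\Pi,y)$.
No remaining route uses a marked path with $\ell_j=t$.
So we can replace every occurrence of a marked path $W_j$ by the shortcut $(u_j,v_j,\ell_j+\theta)\in S'$, and delete the marked paths.
The result is a plan with load $c/2$, of value at least $s_w(y)-\theta hN$.
The three losses add up to $10\theta hN$.
\end{proof}

We say that a call \emph{succeeds} if the conclusions of \Cref{lem:valid,lem:value} both hold.

\subsection{Covering One Scale}\label{sec:scale}

In a phase with parameter $N$, let $c_0=2^{\lceil\log_2(hN)\rceil}$, so that $hN\le c_0\le2hN$.
The phase runs $\textsc{Halve}(c)$ for $c=c_0,c_0/2,\dots,1$.
This makes at most $J$ calls.

\begin{lemma}\label{lem:scale}
Suppose that $w$ has an $(h,Q,\eta)$-hopset at scale $t$, and that all calls up to the end of this scale succeed.
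Then, at the end of the scale, every pair at distance at most $(1-\gamma/4)t$ is covered.
\end{lemma}
\begin{proof}
For $0\le i\le I$, let $X_i$ be the set of pairs at distance at most $t_i$ that are not covered after $i$ phases.
We prove $|X_i|\le n^2(3/4)^i$ by induction.
This suffices, because $n^2(3/4)^I<1$ and $t_I=(1-\gamma/4)t$.
The case $i=0$ is clear.

Consider phase $i$, and assume $|X_i|\le N$.
Let $A\subseteq X_i$ consist of the pairs at distance at most $t_{i+1}$.
Use the hopset as the hidden family, and route each pair of $A$ through it.
Each route has length at most $t_{i+1}+\eta t=t_i-\eta t$, and so has gain $\eta t$.
Since $c_0\ge hN$, this is a plan with load $c_0$, and its value is $\eta t|A|$.

By \Cref{lem:value} and the choice of $M$, the calls of the phase lose at most $10J\theta hN\le\eta tN/4$ in total.
So at the end of the phase there is a plan with load $1/2$ and value at least $\eta t(|A|-N/4)$.
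Its routes use no hidden paths, and at least $|A|-N/4$ of them have positive gain.

A route of positive gain is a walk in $S$ of length less than $t_i\le t$, so its pair is now covered.
All shortcuts are valid, so this pair is at distance less than $t_i$.
It also lies in $U$, and hence in $X_i$.
Thus at least $|A|-N/4$ pairs of $X_i$ have become covered.
Together with $X_{i+1}\subseteq A$, this gives
\[
 |X_{i+1}|\le\min\{|A|,\ 5N/4-|A|\}\le5N/8\le3N/4.\qedhere
\]
\end{proof}

\subsection{Putting Together}\label{sec:together}

\begin{proof}[Proof of \Cref{thm:meta}]
Let
\[
 \beta=\frac{40IJQ\lambda M}{\gamma\varepsilon}=O(\varepsilon^{-1}\gamma^{-2}hQ\log^5n).
\]
The algorithm first computes $D_0$ by \Cref{lem:base}.
It then treats the scales $t=\beta(1+\gamma/4)^j$ for $j=0,1,\dots$, stopping after the first one that is at least $2R/\gamma$.
For each pair, it outputs the minimum $D$ of $D_0$ and the distance in $S$.

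By \Cref{lem:private}, each call at scale $t$ is $(4Q\lambda M/t)$-DP, and the scale has at most $IJ$ calls.
The sum of $1/t$ over all scales is at most $(1+4/\gamma)/\beta\le5/(\gamma\beta)$.
So the privacy parameters of all calls add up to at most $20IJQ\lambda M/(\gamma\beta)=\varepsilon/2$.
Together with $D_0$, the algorithm is $\varepsilon$-DP.
This argument makes no assumption on $w$.

Since $\beta\ge1/\varepsilon$ and $\gamma^{-1},h\le n$, both the number of calls and each $K$ are bounded by a fixed polynomial in $n$.
Conditioned on the past, a call fails with probability at most $(K+1)e^{-\lambda}$.
For large $C$, it follows that with probability at least $1-n^{-2}$ all calls succeed and the conclusion of \Cref{lem:base} holds.
Assume this event.
Then all shortcuts are valid, so $D\ge d$.

For the upper bound, fix a pair at distance $x$.
If $x\ge R/\gamma$, then its estimate is at most $x+R\le(1+\gamma)x$.
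Otherwise, there is a smallest scale $t$ in our list with $x\le(1-\gamma/4)t$.
By \Cref{lem:scale}, the estimate is at most $t$.
Either $t=\beta$, or the minimality of $t$ gives
\[
 t\le\frac{1+\gamma/4}{1-\gamma/4}\,x\le(1+\gamma)x.\qedhere
\]
\end{proof}

\section{Low-Congestion Hopsets}\label{sec:hopset}

This section proves \Cref{thm:hopset,thm:main}.
The weights are fixed, and the construction may use them freely.

\subsection{Definitions}

A family of paths is \emph{$(L,c)$-sparse} if each member has weight at most $L$ and each ball $B(x,3L)$ meets at most $c$ members.
Such a family has congestion at most $c$.

To \emph{cut} a path at length $L'>0$, we take its longest prefix of weight at most $L'$, skip the next edge, and repeat on the rest.
This writes the path as $P_1e_1P_2\cdots e_{r-1}P_r$.
Each \emph{piece} $P_i$ has weight at most $L'$, and $w(P_i)+w(e_i)>L'$ for $i<r$.
In particular, a path of weight $x$ has at most $x/L'+1$ pieces.

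For a nonempty set $Z\subseteq V$, fix a spanning shortest-path forest rooted at $Z$.
A \emph{$Z$-connector} is the path in this forest between a vertex and its root, which is a nearest vertex of $Z$.

\subsection{Rerouting through Hubs}

\begin{lemma}\label{lem:hubs}
Let $\cP$ be $(L,c)$-sparse with $L>0$ and $c\ge1$.
Let $b\ge8$ and $L'=L/b$.
Then there are a set $Z\subseteq V$ and an $(L',5bc^{2/3})$-sparse family $\cP'$ with the following property.
For every $P\in\cP$, there is a walk $P^*$ with the same endpoints such that
\begin{enumerate}
\itemsep=0pt
\item $w(P^*)\le w(P)+16L'$, and
\item $P^*$ is a concatenation of $q$ members of $\cP'$, at most $q$ single edges, and at most two $Z$-connectors, for some $q\le w(P^*)/L'+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut every member of $\cP$ at length $L'$.
Each member yields at most $b+1\le2b$ pieces.
Initially $Z$ is empty and all pieces are unassigned.
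While some ball $B(z,3L')$ meets at least $2bc^{2/3}$ unassigned pieces, add $z$ to $Z$ and assign all these pieces to $z$.
We call the vertices of $Z$ \emph{hubs}.
Every vertex of an assigned piece is within distance $4L'$ of a hub.

For every two hubs at distance at most $2L$, possibly equal, fix one shortest path between them and cut it at length $L'$.
Let $\cP'$ consist of the pieces of these \emph{hub paths} and the unassigned pieces of $\cP$.

We first check sparsity.
Fix $x\in V$.
By the stopping rule, $B(x,3L')$ meets fewer than $2bc^{2/3}$ unassigned pieces.
If it meets a hub path, then both ends of that path lie in $B(x,2L+3L')$.
Each hub in this ball has at least $2bc^{2/3}$ pieces assigned to it, and they all meet $B(x,2L+6L')\subseteq B(x,3L)$.
The latter ball meets at most $c$ members of $\cP$, and hence at most $2bc$ of their pieces.
No piece is assigned twice, so there are at most $c^{1/3}$ such hubs.
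Thus $B(x,3L')$ meets at most $c^{2/3}$ hub paths, each with at most $2b+1$ pieces.
In total it meets at most $(4b+1)c^{2/3}\le5bc^{2/3}$ members of $\cP'$.

Now let $P\in\cP$.
If no piece of $P$ is assigned, then $P^*=P$ works.
Otherwise, let $x$ be the first vertex of its first assigned piece, and let $x'$ be the last vertex of its last assigned piece.
The connectors from $x$ and $x'$ have weight at most $4L'$ each.
Call their roots $z$ and $z'$.
Writing $P[x,x']$ for the subpath between $x$ and $x'$, we have
\[
 d(z,z')\le w(P[x,x'])+8L'\le2L .
\]
Obtain $P^*$ by replacing $P[x,x']$ with the connector from $x$ to $z$, the hub path from $z$ to $z'$, and the connector from $z'$ to $x'$.
This adds at most $16L'$ to the weight.

All pieces on $P^*$ belong to $\cP'$.
Except for the last piece of the hub path and the last piece of $P$, each is followed on $P^*$ by an edge with which it weighs more than $L'$.
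Here we follow $P^*$ in the direction in which $P$ was cut.
If the hub path was cut in the opposite direction, we read that part backwards.
This gives $q\le w(P^*)/L'+2$.
The parts before $x$ and after $x'$ each have as many single edges as pieces, and the hub path has one fewer.
\end{proof}

\subsection{Putting Together}

\begin{proof}[Proof of \Cref{thm:hopset}]
Fix a scale $t$, and put $L_j=t/b^j$.
Let $\cP_0$ contain one shortest path for each pair at distance at most $t$.
It is $(L_0,c_0)$-sparse with $c_0=n^2$.
Applying \Cref{lem:hubs} $k$ times gives hub sets $Z_1,\dots,Z_k$ and $(L_j,c_j)$-sparse families $\cP_j$, where $c_{j+1}=5bc_j^{2/3}$.
By induction,
\[
 c_j\le(5b)^3\,(n^2)^{(2/3)^j},
\]
so the choice of $k$ gives $c_k\le250b^3$.

Let $\cH$ consist of $\cP_k$, one copy of each edge of $G$, and the families of \Cref{lem:tree} for the trees of the forests rooted at $Z_1,\dots,Z_k$.
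Its congestion is at most $250b^3+1+k(\log_2n+1)$.

Fix a pair at distance $x\le t$, and start from its path in $\cP_0$.
In round $j+1$, replace each occurrence of a member $P$ of $\cP_j$ by $P^*$.
Single edges and connectors from earlier rounds are left in place.
Let $x_j$ be the weight of the walk after $j$ rounds, and let $q_j$ be the number of occurrences of members of $\cP_j$ in it.
Then $x_0=x$, $q_0=1$, and
\[
 x_{j+1}\le x_j+16L_{j+1}q_j,\qquad q_{j+1}\le x_{j+1}/L_{j+1}+2q_j .
\]
We claim that $x_j\le x+64jt/b$ and $q_j\le4b^j$ for $j\le k$.
If both hold for some $j<k$, then the first recurrence gives $x_{j+1}\le x+64(j+1)t/b\le x+\eta t\le2t$.
The second then gives $q_{j+1}\le2b^{j+1}+8b^j\le4b^{j+1}$.
This proves the claim.

The final walk has weight at most $x+\eta t$.
It consists of $q_k$ members of $\cP_k$, at most $\sum_{j=1}^kq_j$ single edges, and at most $2\sum_{j<k}q_j$ connectors.
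Each of these numbers is $O(b^k)$.
By \Cref{lem:tree}, each connector is a concatenation of $O(\log n)$ members of $\cH$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
Take $\eta=\Theta(\gamma/\log n)$ from \Cref{thm:meta}.
In \Cref{thm:hopset}, we then have $k=O(\log\log n)$ and $b=O(\gamma^{-1}\log n\log\log n)$.
The resulting bounds $h$ and $Q$ depend only on $n$ and $\gamma$, and satisfy $hQ=(\gamma^{-1}\log n)^{O(\log\log n)}$.
Run the algorithm of \Cref{thm:meta} with these bounds.
\end{proof}

\section{Special Cases}\label{sec:special}

Both cases use the same construction.
Fix $t>0$ and $\eta\in(0,1]$.
A \emph{portal} is a subgraph $G'$ of $G$ together with a vertex $p$ of $G'$.
Its \emph{region} is the set of vertices within distance $2t$ of $p$ in $G'$.

\begin{lemma}\label{lem:portal}
Suppose that a family of portals has two properties.
Every vertex lies in at most $q$ regions.
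For every pair $u,v$ with $d(u,v)\le t$, some portal $(G',p)$ satisfies $d_{G'}(u,p)+d_{G'}(p,v)\le d(u,v)+\eta t$.
Then there is an $(O(\log n),O(q\log n),\eta)$-hopset at scale $t$.
\end{lemma}
\begin{proof}
For each portal $(G',p)$, take a shortest-path tree of $G'$ that is rooted at $p$ and spans the region, and apply \Cref{lem:tree} to it.
Each edge lies in at most $q$ of these trees.
Since $d(u,v)+\eta t\le2t$, both vertices of a pair lie in the region of its portal, and we join them through the root.
\end{proof}

\subsection{Planar Graphs}

We use the following separator theorem~\cite{LT,Thorup}.
For every rooted spanning tree of a connected planar graph, there are three tree paths starting at the root whose deletion leaves components with at most half of the vertices each.

\begin{proof}[Proof of \Cref{thm:planar}]
Apply the separator theorem to a shortest-path tree of $G$, and recurse on the remaining components.
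Each vertex lies in at most $\log_2n+1$ of the components $G'$ that arise, counting $G$ itself.
Each $G'$ has three separator paths, which are shortest paths in $G'$.
On each separator path, choose a maximal set of vertices at pairwise distance more than $\eta t/2$ in $G'$.
For every chosen vertex $p$, make $(G',p)$ a portal.

If the regions of two portals on one separator path share a vertex, then the portals are within distance $4t$ along that path.
So a vertex lies in at most $8/\eta+1$ regions per separator path, and $q=O(\eta^{-1}\log n)$.

Given a shortest $u$--$v$ path in $G$, descend the recursion until the path first meets a separator.
It then lies entirely in the current component $G'$.
By maximality, it passes within distance $\eta t/2$ in $G'$ of a portal of $G'$.
The detour to this portal costs at most $\eta t$.

\Cref{lem:portal} now gives $h=O(\log n)$ and $Q=O(\eta^{-1}\log^2n)$.
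With $\eta=\Theta(\gamma/\log n)$, \Cref{thm:meta} yields additive error $O(\varepsilon^{-1}\gamma^{-3}\log^9n)$.
\end{proof}

\subsection{Doubling Metrics}

The distance $d$ has doubling dimension at most $\kappa$ if every ball is covered by $2^\kappa$ balls of half the radius.
This is a property of the private weights.
The algorithm remains private when it fails.

\begin{proof}[Proof of \Cref{thm:doubling}]
Choose a maximal set of vertices at pairwise distance more than $\eta t/2$, and make $(G,p)$ a portal for each of its members $p$.
Every vertex $u$ is within distance $\eta t/2$ of a portal, so the detour from any path starting at $u$ costs at most $\eta t$.
A ball of radius $2t$ is covered by at most $(16/\eta)^\kappa$ balls of radius $\eta t/4$, each containing at most one portal.
Hence $q\le(16/\eta)^\kappa$.
Apply \Cref{lem:portal} and \Cref{thm:meta}.
\end{proof}

\end{document}
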